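\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\clip}{clip}

\title{FIXP-membership for Problems with Exact Algebraic Solutions:\\ A General Approach via Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that branching, adaptivity and passage to the limit add no power to FIXP, the class that captures exact Nash equilibria. Suppose that solutions of a problem can be recognized in polynomial time with real arithmetic, and that they arise as limits of Kakutani fixed points of correspondences with efficiently computable selections. Then finding an \emph{exact} solution is in FIXP. The selections may be discontinuous, and no rate of convergence or constraint qualification is needed. We also obtain a machine model: FIXP is polynomial time over the reals with a Kakutani oracle. In particular, it is closed under Turing reductions. The main new component is a \emph{rounding gate}, which turns an infinitesimally accurate solution of a polynomial system into an exact one, however singular the system is.

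As applications, we show that computing an exact sequential equilibrium is FIXP-complete and that exact consensus halving is BU-complete. The corresponding earlier completeness results concern approximation.
\end{abstract}

\section{Introduction}

Many total search problems in economics, such as finding equilibria of games and markets, have solutions that are necessarily irrational. Etessami and Yannakakis \cite{EY} introduced the class FIXP for the task of finding such solutions exactly, and showed that three-player Nash equilibrium is complete for it. The class continues to be the right answer for exact problems, most recently for Hylland--Zeckhauser markets \cite{LTY} and auto-bidding auctions \cite{HLY,Shi}.

The definition of FIXP is rigid. A membership proof must exhibit one arithmetic circuit, without conditional branching, \emph{all} of whose fixed points are exact solutions. Existence proofs seldom have this form. They typically perturb the problem, apply Kakutani's theorem to discontinuous best responses, and let the perturbation tend to zero.

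Filos-Ratsikas, Hansen, H{\o}gh and Hollender set out to make existence proofs double as membership proofs. Their OPT-gate for FIXP \cite{F23} and their linear-OPT-gate for PPAD \cite{F24} allow convex programs to be placed inside a circuit. Limit arguments remain out of reach of these gates. Indeed, for pacing equilibria and rental harmony, \cite{F24} has to replace the known existence proofs with new ones that avoid limits. We show that for FIXP this is unnecessary in general.

\subsection{A General Tool for FIXP-membership: The Limit Theorem}

A \emph{real algorithm} is a polynomial-time algorithm that can add, multiply, divide and compare real numbers at unit cost. Our main result (Theorem~\ref{thm:main}) is informally the following.

\begin{quote}
Suppose that, for every $\eps>0$, a candidate solution is obtained by a sequence of applications of Kakutani's theorem, and that a real algorithm can pick an element from each value of the correspondences involved. Suppose also that every limit of candidates as $\eps\to0$ is a solution, and that a real algorithm recognizes solutions. Then finding an exact solution is in FIXP.
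\end{quote}

The theorem also characterizes the class. A problem is in FIXP if and only if it is solved by a real algorithm with an oracle for Kakutani fixed points (Theorem~\ref{thm:machine}). This plays for FIXP the role that the real verification theorem of Erickson, van der Hoog and Miltzow \cite{EHM} plays for $\exists\R$. It implies that FIXP is closed under Turing reductions, as PPAD is by a result of Buss and Johnson \cite{BJ}.

\subsection{Applications of the Limit Theorem}

Table~\ref{tab} lists the applications. For sequential equilibria, the membership proof is the classical existence proof together with an algorithm that recognizes an equilibrium. For consensus halving, we resolve the question of BU-completeness left open by Deligkas, Fearnley, Melissourgos and Spirakis \cite{DFMS}.

\begin{table}[h]
\centering\small
\begin{tabular}{|p{4.4cm}|p{5.8cm}|p{4.3cm}|}
\hline
Exact problem & Closest earlier result & This work\\ \hline
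Fixed points of continuous maps computed with branching & In PPAD for piecewise-linear maps \cite{EY} & FIXP-complete\\ \hline
Kakutani fixed points & Weak approximation in PPAD \cite{PVZ} & FIXP-complete\\ \hline
Sequential equilibrium & Approximation is FIXP$_a$-complete \cite{Ete} & FIXP-complete\\ \hline
Envy-free cake cutting & In FIXP for valuation circuits \cite{F23} & In FIXP for closed preferences\\ \hline
Consensus halving & FIXP-hard and in BU \cite{DFMS}; approximation is BU$_a$-complete \cite{BHH} & BU-complete\\ \hline
\end{tabular}
\caption{Summary of results. The subscript $a$ denotes the task of finding a rational point within a given distance of an exact solution.}\label{tab}
\end{table}

\subsubsection{Earlier Approaches}

\paragraph{Optimization gates.} The gates of \cite{F23,F24} are exact by design, and each solves a specified family of convex programs. The conclusion of \cite{F24} asks what can be done with approximate constructions. Hansen, Li and Nie \cite{HLN} recently used the linear-OPT-gate to place an approximate equilibrium problem in PPAD. Our result goes in another direction, since it extracts exact solutions from approximate constructions.

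\paragraph{Virtual infinitesimals.} By repeated squaring, a circuit can compute a doubly exponentially small number, which then behaves like an infinitesimal. Etessami, Hansen, Miltersen and S{\o}rensen \cite{EHMS} used this for trembling hand perfection, and it also underlies \cite{Ete,BHH}. We use it too. On its own, the method produces a point that is extremely close to a solution, which is why these results concern approximation.

\paragraph{Approximation and rounding.} For piecewise-linear problems, a sufficiently good approximation can be rounded by linear programming \cite{EY}. This is the step for which we supply a nonlinear counterpart. Newton's method cannot serve, as it is not exact and may fail at singular solutions.

\subsection{The Rounding Gate vs the OPT-gates}

Like the OPT-gates, the rounding gate only has to be correct at a fixed point. The program that it solves, however, is not convex. Given a point $c$ infinitesimally close to a zero of a polynomial $g\ge0$, the gate finds a stationary point of $g$ on the box of radius $r$ around $c$. We prove that \emph{every} such point is an exact zero if $r$ is infinitesimal, is much larger than the error in $c$, and \emph{$c$ does not depend on $r$}. The statement is a relative of Milnor's lemma on gradients near a zero \cite{Mil}.

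The last condition is essential, and it is not automatic, because $c$ is itself an arbitrary fixed point. We enforce it with a generic perturbation. The same perturbation lets later parts of the circuit branch on the results of earlier parts. To handle branching \emph{inside} a fixed point computation, we combine the sampling idea of Daskalakis, Goldberg and Papadimitriou \cite{DGP} with identity testing at a generic point, as in Koiran \cite{Koi}. The result is a circuit version of Cellina's approximate selection theorem \cite{Cel}.

\subsection{Organization of the Paper}

Section~\ref{sec:pre} contains the definitions. Section~\ref{sec:main} states and proves the limit theorem and derives the machine model. Sections~\ref{sec:games} and~\ref{sec:fair} treat games and fair division, and Section~\ref{sec:end} describes what remains open.

\section{Preliminaries}\label{sec:pre}

\subsection{The class FIXP}

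An \emph{arithmetic circuit} has gates in $\{+,-,\times,\div,\max,\min\}$ and rational constants. The basic FIXP problem is to find a fixed point of a map from a rational polytope to itself, given by an arithmetic circuit that never divides by zero on the polytope. FIXP consists of the real-valued search problems that \emph{SL-reduce} to it. This means that instances are mapped in polynomial time, and that each coordinate of a solution is recovered as an efficiently computable rational affine function of one coordinate of the fixed point. Finding a Nash equilibrium of a three-player game is FIXP-complete \cite{EY}.

We write $\clip_{[0,1]}$ for coordinatewise truncation to $[0,1]$, and $\clip$ for truncation to $[-1,1]$. For $\delta>0$, the \emph{soft sign} is
\[\sigma_\delta(v)=\clip_{[0,1]}(v/\delta-1)-\clip_{[0,1]}(-v/\delta-1).\]
It equals $0$ when $|v|\le\delta$, and $\sgn v$ when $|v|\ge2\delta$.

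\subsection{Real algorithms and sign circuits}

A \emph{real algorithm} is a polynomial-time Blum--Shub--Smale machine \cite{BSS} with rational constants. A \emph{sign circuit} has gates in $\{+,-,\times,\sgn\}$ and rational constants. Once the discrete input and the number of real inputs are fixed, a real algorithm can be unrolled into a sign circuit in polynomial time. As usual, control flow is encoded by $0/1$ values and numbers are stored as fractions. The output is then a vector of numerators $p$ together with a denominator $q>0$.

Number the sign gates of such a circuit $1,\dots,J$ in topological order. Let $P_j(z,s)$ be the polynomial entering gate $j$ on input $z$, when the earlier sign gates are replaced by variables $s_1,\dots,s_{j-1}$. The \emph{sign vector} of $z$ is the vector $s$ with $s_j=\sgn P_j(z,s)$ for all $j$. A \emph{verifier} is a sign circuit that \emph{accepts} $z$ when $s_J=1$.

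\subsection{Infinitesimals}

Fix symbols $t_1,\dots,t_m$. For $q,q'\in\Q^m$, declare $t^q<t^{q'}$ if the last nonzero entry of $q-q'$ is positive. Thus each symbol is smaller than all positive powers of the earlier ones, and we write $t_1\gg\dots\gg t_m$. Let $\Omega$ be the field of Hahn series in these monomials with real coefficients. A nonzero series has a largest, or \emph{leading}, monomial, whose coefficient gives its sign.

For a set $S$ of symbols, $\Omega_S$ is the subfield of series involving only $S$. All these fields are real closed, and $\Omega_\emptyset=\R$. An element is \emph{infinitesimal over} a subfield if its absolute value is below every positive element of that subfield. It is \emph{infinitesimal} if this holds over $\R$, and \emph{bounded} if its absolute value is below some real number. We use the following standard facts.

\begin{enumerate}
\item[(I1)] The symbols outside $S$ are algebraically independent over $\Omega_S$. An element of $\Omega$ that is algebraic over $\Omega_S$ belongs to $\Omega_S$.
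\item[(I2)] Let $S\subseteq S'$, and let all symbols in $T$ be smaller than all symbols in $S'$. For bounded $a\in\Omega_{S\cup T}$, let $\st_S(a)\in\Omega_S$ be the sum of the terms of $a$ that are free of $T$. Then $a-\st_S(a)$ is infinitesimal over $\Omega_{S'}$. The map $\st_S$ is a monotone ring homomorphism. We write $\st$ for $\st_\emptyset$.
\item[(I3)] First-order statements transfer between a real closed field and its real closed extensions. In particular, a closed semialgebraic set defined over $\Omega_S$ contains $\st_S(a)$ whenever its extension contains $a$.
\item[(I4)] The map $D_j$ that multiplies the coefficient of each $t^q$ by $q_j$ is a derivation of $\Omega$ that vanishes on $\R$. It maps infinitesimals to infinitesimals. If $G$ has leading monomial $t^q$, then $D_jG/G-q_j$ is infinitesimal.
\end{enumerate}

\section{A General Tool for FIXP-membership: The Limit Theorem}\label{sec:main}

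\begin{definition}[Kakutani program]
A \emph{Kakutani program} has $k$ stages of dimension $n$. Stage $i$ consists of a correspondence $\Phi_i(\eps,h,x)\subseteq[0,1]^n$, semialgebraic jointly in all its arguments, and a sign circuit computing a function $A_i(\eps,h,x)=p/q$. Here $x\in[0,1]^n$, and $h=(x^1,\dots,x^{i-1})$ is the history.

A sequence $(x^1,\dots,x^i)$ is a \emph{partial run} for $\eps$ if $x^j\in\Phi_j(\eps,x^1,\dots,x^{j-1},x^j)$ for all $j\le i$. It is a \emph{run} if $i=k$. For every $\eps\in(0,1)$ and every partial run $h$ of length $i-1$, we require that:
\begin{itemize}
\item[-] the correspondence $x\mapsto\Phi_i(\eps,h,x)$ has a closed graph and convex values;
\item[-] $q>0$ and $A_i(\eps,h,x)\in\Phi_i(\eps,h,x)$ for all $x\in[0,1]^n$.
\end{itemize}
A \emph{limit run} is the limit of a sequence of runs along which $\eps\to0$.
\end{definition}

No continuity in $\eps$ or $h$ is required, and $A_i$ may be discontinuous in $x$ as well. Only the circuits $A_i$ have to be given explicitly.

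\begin{theorem}[Limit theorem]\label{thm:main}
Consider a Kakutani program and a verifier $V$ on $\R^{kn}$ such that either
\begin{enumerate}
\item[(a)] $V$ accepts every limit run, or
\item[(b)] the program does not depend on $\eps$, and $V$ accepts every run.
\end{enumerate}
From $A_1,\dots,A_k$ and $V$ we can construct, in polynomial time, an arithmetic circuit $F$ mapping a box to itself with the following property. In every fixed point of $F$, a designated block of coordinates is a point of $[0,1]^{kn}$ accepted by $V$.
\end{theorem}

The proof is in Section~\ref{sec:proof}.

\begin{remark}
A stage may be posed on a product of simplices instead of a cube. To do so, first retract the cube onto that product. For one simplex, divide $x$ by its coordinate sum if the sum exceeds $1$, and otherwise spread the deficit evenly. A stage may also simply compute a function of $(\eps,h)$, by taking $\Phi_i$ to be a constant singleton.
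\end{remark}

\subsection{A Machine Model for FIXP}

A \emph{Kakutani query} consists of two sign circuits, which may contain real constants. The first decides the graph of a correspondence $\Phi$ from $[0,1]^n$ to itself that has a closed graph and convex values. The second computes a selection $A(x)\in\Phi(x)$. The oracle replies with an arbitrary $x\in\Phi(x)$. An algorithm \emph{solves} a problem with this oracle if, whatever the replies, all its queries have this form and its output is a solution.

\begin{theorem}\label{thm:machine}
A search problem with solutions in $[0,1]^d$ is in FIXP if and only if some real algorithm solves it with a Kakutani oracle.
\end{theorem}

\begin{proof}
A FIXP problem SL-reduces to three-player Nash equilibrium, which is a single query to the best-response correspondence.

Conversely, pad the algorithm so that it makes $k-1$ queries, all of the same dimension $n\ge d$. A real algorithm can recompute the $i$th query from the earlier replies and evaluate its two circuits. The queries therefore form a Kakutani program that does not depend on $\eps$. Add a last stage that computes the output. The graph circuits give a verifier that accepts exactly the runs, and Theorem~\ref{thm:main}(b) applies.
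\end{proof}

\begin{corollary}
The following hold.
\begin{enumerate}
\item A problem with solutions in $[0,1]^d$ that a real algorithm solves by adaptive calls to FIXP problems is in FIXP.
\item Answering a Kakutani query with rational constants is FIXP-complete. So is finding a fixed point of a continuous self-map of $[0,1]^n$ given by a sign circuit.
\item Computing the first $b$ binary digits of an exact Nash equilibrium of a three-player game, with $b$ in unary, is in FIXP$_a$.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first item, each call can be replaced by a query. For the second, membership takes one query, and hardness holds for the best-response correspondence and for Nash's continuous map, respectively. For the third, query an equilibrium and extract its digits by comparisons. The output is a $0/1$ vector, so it can be read from any point within distance $1/3$ of a fixed point of the resulting circuit.
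\end{proof}

\subsection{Construction and proof for the limit theorem}\label{sec:proof}

We first build $F$ with symbolic positive parameters, and analyze it over $\Omega$. The parameters are ordered as
\[r\ \gg\ \eps\ \gg\ \mathcal B_k\ \gg\ \mathcal B_{k-1}\ \gg\ \cdots\ \gg\ \mathcal B_1 ,\]
so earlier stages are more accurate than later ones. Each block $\mathcal B_i$ consists of the entries of $n$-vectors $\gamma,\eta,v_0,\dots,v_n$, followed by a smallest symbol $\delta$. We suppress the index $i$ on these. In case (b), fix the input $\eps$ of the circuits to $1/2$ and omit the symbol $\eps$ throughout.

\subsubsection{Construction of the circuit $F$}

Let $d=kn$. The variables of $F$ are $c=(c^1,\dots,c^k)\in[0,1]^d$, $u\in[-1,1]^d$ and $y\in[0,1]^d$.

\paragraph{The gate for stage $i$.} Put $\tilde a=(\eps,c^1,\dots,c^{i-1})$. Consider the sign circuit for $(a,z)\mapsto A_i(a,\clip_{[0,1]}z)$, with gate polynomials $P_j(a,z,s)$ and outputs $p(a,z,s)$ and $q(a,z,s)$. Its \emph{soft evaluation at $z$} computes, for $j=1,\dots,J$,
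\begin{align*}
s_j&=\sigma_\delta\big(P_j(\tilde a,z,s)\big),\\
\omega_j&=\max\{0,|P_j(\tilde a,z,s)|-2\delta\}+\max\{0,\delta-|P_j(\tilde a,\gamma,s)|\}.
\end{align*}
It returns the weight $w=\min\{1,\omega_1,\dots,\omega_J\}$ and the values $p(\tilde a,z,s)$ and $q(\tilde a,z,s)$. The second term of $\omega_j$ is there to detect tests that vanish identically.

Let $(w_\ell,p_\ell,q_\ell)$ be the result of the soft evaluation at $x+v_\ell$, for $\ell=0,\dots,n$, and define
\[H(x)=\frac{\sum_\ell w_\ell p_\ell}{\max\{\delta^2,\sum_\ell w_\ell q_\ell\}}.\]
The circuit $F$ maps $c^i$ to $\clip_{[0,1]}(H(c^i)+\eta)$.

\paragraph{The rounding gate.} We may assume that $V$ rejects all points outside $[0,1]^d$. Let $P^V_j$ be its gate polynomials. On input $c$, the gate computes $s_j=\sigma_r(P_j^V(c,s))$ for each $j$ in turn, and forms
\[g(z)=\sum_j(1-s_j^2)\,P_j^V(z,s)^2 .\]
The gradient of $g$ in $z$ has a circuit of polynomial size, by the product rule. The circuit $F$ maps
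\[u\mapsto\clip\big(u-\nabla g(c+ru)\big),\qquad y\mapsto\clip_{[0,1]}(c+ru).\]

All divisors in $F$ are positive. Hence, for any positive values of the parameters, $F$ is a continuous self-map of its box.

\subsubsection{Construction of the parameters}

The next lemma is the virtual infinitesimal technique of \cite{EHMS}, for several symbols at once.

\begin{lemma}\label{lem:inst}
Let $\psi(t_1,\dots,t_m)$ be a universal first-order formula of size $s\ge m$, with polynomials of degree at most two and rational coefficients. Suppose that $\psi$ holds in $\Omega$ at the symbols $t_1,\dots,t_m$. There is a fixed polynomial $b$ such that $\psi$ holds in $\R$ at $t_j=2^{-B^j}$, where $B=2^{b(s)}$. These numbers are computed by a circuit of size polynomial in $s$.
\end{lemma}

\begin{proof}
By quantifier elimination \cite[Theorem 14.16]{BPR}, $\psi$ is equivalent over all real closed fields to a Boolean combination of sign conditions on integer polynomials in $t$. Their degree $D$ and coefficient bit length $\beta$ are at most $2^{\mathrm{poly}(s)}$.

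Choose $B\ge4D$ with $B/2>\beta+m\log_2(D+1)$. Suppose that $t^q<t^{q'}$ are monomials of degree at most $D$. Then $\sum_j(q_j-q'_j)B^j\ge B/2$, so after substitution the first is at most $2^{-B/2}$ times the second. Each polynomial has at most $(D+1)^m$ terms, so its leading term outweighs all the others together. It therefore has the same sign after substitution as in $\Omega$. Finally, $t_j$ is obtained from $1/2$ by $j\cdot b(s)$ squarings.
\end{proof}

With one variable per gate, the statement ``in every fixed point of $F$, the verifier accepts $y$'' is such a formula, of polynomial size. It thus suffices to prove this statement over $\Omega$. For the rest of the proof, we fix a fixed point $(c,u,y)$ with coordinates in $\Omega$.

\subsubsection{Analysis: The stages approximate a run}

Let $K=\Omega_{\{\eps\}}$, which is $\R$ in case (b), and let $\st_K$ denote the corresponding map of (I2). Let $L_i$ be the subfield of series in $\eps$ and $\mathcal B_1,\dots,\mathcal B_i$.

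\begin{proposition}\label{prop:run}
For every $i$, the entries of $c^i$ belong to $L_i$. The points $x^i=\st_K(c^i)$ form a run over $K$.
\end{proposition}

\begin{proof}
Assume the claim for the stages before $i$, and let $a=(\eps,x^1,\dots,x^{i-1})$. By (I3), the requirements on stage $i$ hold at $a$. Call an element \emph{negligible} if it is infinitesimal over the field of series in $\eps$ and $\mathcal B_i,\dots,\mathcal B_k$. A negligible element is smaller than every power of $\delta$. By (I2), $\tilde a-a$ is negligible. Replacing $a$ by $\tilde a$ in any $P_j$, $p$ or $q$ therefore causes a negligible error, since all arguments are bounded.

\medskip\noindent\emph{Step 1: Positive weight implies correct signs.} Suppose that the soft evaluation at a bounded point $z$ has $w>0$. We show by induction on $j$ that $s$ is the sign vector of $(a,z)$. If $s_1,\dots,s_{j-1}$ are correct, then $P=P_j(a,\cdot,s)$ is a polynomial over $K$. Since $\omega_j>0$, one of two cases holds.
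\begin{itemize}
\item[-] $|P_j(\tilde a,z,s)|>2\delta$. Then $s_j=\sgn P(z)$.
\item[-] $|P_j(\tilde a,\gamma,s)|<\delta$. Then $|P(\gamma)|<2\delta$. As $P(\gamma)$ involves only symbols larger than $\delta$, it is zero. By (I1), $P$ is the zero polynomial. Hence $P_j(\tilde a,z,s)$ is negligible, and $s_j=0=\sgn P(z)$.
\end{itemize}

\medskip\noindent\emph{Step 2: Some sample has large weight.} Let $\mathcal P$ be the finite set of nonzero polynomials among $P_j(a,\cdot,s)$ and $q(a,\cdot,s)$, over all $j$ and all $s\in\{-1,0,1\}^J$. Define
\[\mu(x)=\max_{0\le\ell\le n}\ \min_{P\in\mathcal P}|P(x+v_\ell)|.\]
If $\mu(x)=0$, then each $v_\ell$ satisfies a nontrivial polynomial equation over $K(x)$. The transcendence degree of $K(x,v_0,\dots,v_n)$ over $K$ is then at most $n+(n+1)(n-1)<n(n+1)$, contradicting (I1). So $\mu$ has no zero.

The function $\mu$ is continuous and semialgebraic over the field of series in $\eps,v_0,\dots,v_n$. By (I3), it attains a positive minimum on $[0,1]^n$, and this minimum lies in that field. In particular, $\mu(c^i)>4\delta$.

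Let $\ell$ attain the maximum in $\mu(c^i)$, and follow the soft evaluation at $c^i+v_\ell$ gate by gate. If $P_j(a,\cdot,s)$ is nonzero, the first term of $\omega_j$ exceeds $\delta$. If it is zero, the second term exceeds $\delta/2$. In both cases $s_j$ is correct, as in Step 1. Thus $w_\ell\ge\delta/2$. The exact denominator at this sample is a positive value of a polynomial in $\mathcal P$, so it exceeds $4\delta$.

\medskip\noindent\emph{Step 3: The fixed point belongs to $L_i$.} Let $L'$ be the field of series in the symbols of $L_i$ other than $\eta$. The circuit $H$ uses only constants from $L'$, so the entries of $H(c^i)$ lie in $L'(c^i)$. Let $I=\{j:0<c^i_j<1\}$. The other coordinates of $c^i$ are $0$ or $1$, and for $j\in I$,
\[\eta_j=c^i_j-H_j(c^i)\in L'(c^i_I).\]
The field $L'(c^i_I)$ has $|I|$ generators over $L'$ and contains the $|I|$ algebraically independent elements $\eta_I$. Hence it is algebraic over $L'(\eta_I)$. By (I1), the entries of $c^i$ lie in $L_i$.

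\medskip\noindent\emph{Step 4: Its standard part is a Kakutani fixed point.} Put $z_\ell=\clip_{[0,1]}(c^i+v_\ell)$. By Step 1, every sample with $w_\ell>0$ computes the numerator and the positive denominator of $A_i(a,z_\ell)$, up to negligible errors. By Step 2, the weighted sum of the exact denominators exceeds $2\delta^2$. The maximum in $H$ is therefore attained by its second argument, and
\[H(c^i)=\sum_\ell\lambda_\ell A_i(a,z_\ell)+\text{a negligible vector}\]
for some convex weights $\lambda_\ell\in L_i$.

Now $\st_K(z_\ell)=x^i$ and $A_i(a,z_\ell)\in\Phi_i(a,z_\ell)$. Since the graph is closed, (I3) gives $\st_K A_i(a,z_\ell)\in\Phi_i(a,x^i)$. Applying $\st_K$ to the equation $c^i=\clip_{[0,1]}(H(c^i)+\eta)$ expresses $x^i$ as a convex combination of these points. Hence $x^i\in\Phi_i(a,x^i)$.
\end{proof}

Let $x^*=\st(c)$. In case (b), $x^*$ is a run. In case (a), for every real $\rho>0$, the statement ``for some $\eps\in(0,\rho)$ there is a run within distance $\rho$ of $x^*$'' holds over $K$. By (I3) it holds over $\R$, so $x^*$ is a limit run. In either case $V$ accepts $x^*$, and $c$ does not involve $r$.

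\subsubsection{Analysis: Rounding is exact}

The following proposition completes the proof of Theorem~\ref{thm:main}. It holds for any verifier, and we will use it again in Section~\ref{sec:fair}.

\begin{proposition}\label{prop:round}
Let $r=t_1$. Let $c\in\Omega^d$ be bounded and not involve $r$, and suppose that $V$ accepts $x^*=\st(c)$. If $u\in\Omega^d$ satisfies the equation $u=\clip(u-\nabla g(c+ru))$ of the rounding gate, then $V$ accepts $z=c+ru$.
\end{proposition}

\begin{proof}
By (I2), $c-x^*$ is smaller than every power of $r$. A real number is either zero or larger than $3r$ in absolute value. By induction on $j$, the vector $s$ computed by the gate is therefore the sign vector of $x^*$. So $g$ is a sum of squares of rational polynomials, and $g(x^*)=0$.

Let $G=g(z)$. It is nonnegative, and it is infinitesimal because $\st(z)=x^*$. We claim that $G=0$. Put $\lambda_i=|\partial_ig(z)|$ and $\Lambda=\sum_i\lambda_i$. By the equation for $u$, whenever $\lambda_i>0$ we have $u_i\in\{-1,1\}$ and $\partial_ig(z)=-\lambda_iu_i$. For each derivation $D_j$ of (I4), the chain rule gives
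\[D_jG=\sum_i\partial_ig(z)\,D_jz_i=-\sum_{i:\lambda_i>0}\lambda_i\,\big(u_iD_jc_i+D_jr\big).\]
For $j=1$ we have $D_1c=0$ and $D_1r=r$. For $j\ge2$ we have $D_jr=0$, and $D_jc=D_j(c-x^*)$ is an infinitesimal vector not involving $r$, so its entries are below $r^2$ in absolute value. Consequently,
\begin{equation}\label{eq:der}
D_1G=-\Lambda r\le0,\qquad |D_jG|\le\Lambda r^2=r\,|D_1G|\quad(j\ge2).
\end{equation}

Suppose that $G>0$, with leading monomial $t^q$. By (I4), $D_1G/G$ is bounded. Then \eqref{eq:der} makes $D_jG/G$ infinitesimal for $j\ge2$, so $q_j=0$ for all $j\ge2$. Since $G$ is infinitesimal, $q_1>0$. By (I4) again, $D_1G>0$, which contradicts \eqref{eq:der}.

Hence $G=0$, that is, $P^V_j(z,s)=0$ whenever $s_j=0$. When $s_j\ne0$, the value $P_j^V(z,s)$ is infinitesimally close to the nonzero real number $P^V_j(x^*,s)$, and so has sign $s_j$. Thus $z$ has the same sign vector as $x^*$, and $V$ accepts it.
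\end{proof}

\begin{remark}
The proposition fails if $c$ may depend on $r$. Take $g(z)=z_2^2(z_1-z_2)^2$ and $c=(5r/2,0)$. The corner $(3r/2,r)$ of the box is stationary, although $g$ is positive there. This is the reason for Step 3 above.
\end{remark}

\section{Sequential Equilibria in Extensive-Form Games}\label{sec:games}

Consider an explicitly given game tree with perfect recall, rational payoffs and positive rational chance probabilities. Let $\mathcal A$ be the set of actions, where distinct information sets have distinct actions. For a node $h$, let $\chi_h\in\{0,1\}^{\mathcal A}$ record the actions on the path to $h$, and let $\pi_h$ be the product of the chance probabilities on that path.

An \emph{assessment} $(b,\mu)$ specifies, at each information set, a distribution $b$ over its actions and a distribution $\mu$ over its nodes. A fully mixed $b$ induces beliefs $\mu_b(h)\propto\pi_hb^{\chi_h}$. An assessment is \emph{consistent} if it is a limit of pairs $(b',\mu_{b'})$ with $b'$ fully mixed. Let $U_a(b,\mu)$ be the expected payoff of the player who takes action $a$ at its information set, when the node is drawn from $\mu$ and play continues according to $b$. This polynomial is computed by backward induction.

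\begin{definition}[Sequential equilibrium \cite{KW}]
A \emph{sequential equilibrium} is a consistent assessment in which every action with $b_a>0$ maximizes $U_a(b,\mu)$ within its information set.
\end{definition}

This is equivalent to the original definition by the one-shot deviation principle \cite{HJS}.

\paragraph{Features of our proof and the previous result.} Etessami \cite{Ete} showed that approximating a sequential equilibrium is FIXP$_a$-complete. We know of no earlier proof of exact membership. The difficulty is that consistency is itself defined by a limit. With Theorem~\ref{thm:main}, we need only \emph{test} consistency. Finite characterizations are due to Kreps and Wilson \cite{KW} and to Kohlberg and Reny \cite{KR}, and we prove the efficient version that we need.

\begin{lemma}\label{lem:cons}
A real algorithm can decide whether an assessment is consistent.
\end{lemma}

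\begin{proof}
In each information set, choose a node $h'$ with $\mu(h')>0$. Form a list of pairs $(\alpha_j,\beta_j)\in\mathbb Z^{\mathcal A}\times\R_{\ge0}$. It contains $(e_a,b_a)$ for every action $a$, and
\[\Big(\chi_h-\chi_{h'},\ \frac{\pi_{h'}\,\mu(h)}{\pi_h\,\mu(h')}\Big)\]
for every node $h$ in the information set of $h'$. The assessment is consistent if and only if there is a sequence of vectors $w\in\R_{>0}^{\mathcal A}$ along which $w^{\alpha_j}\to\beta_j$ for all $j$. Indeed, such a sequence tends to $b$, so normalizing it at each information set does not change these limits.

Let $J_+=\{j:\beta_j>0\}$ and $J_0=\{j:\beta_j=0\}$. We claim that such a sequence exists if and only if both of the following hold.
\begin{enumerate}
\item Some $\kappa$ satisfies $\alpha_j\cdot\kappa=0$ for $j\in J_+$ and $\alpha_j\cdot\kappa\ge1$ for $j\in J_0$.
\item $\prod_{j\in J_+}\beta_j^{m_j}=1$ for every $m$ in a basis, consisting of integer vectors, of the space $\{m:\sum_{j\in J_+}m_j\alpha_j=0\}$.
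\end{enumerate}

Suppose that the sequence exists. Condition 2 follows by continuity. If Condition 1 fails, Farkas' lemma gives integers $m_j$ with $\sum_jm_j\alpha_j=0$ that are nonnegative and not all zero on $J_0$. Then $\prod_j(w^{\alpha_j})^{m_j}$ is identically $1$ but tends to $0$, a contradiction.

Conversely, Condition 2 implies that the linear system $\alpha_j\cdot\ell=\log\beta_j$, $j\in J_+$, has a solution $\ell$. Take $w=\exp(\ell-\nu\kappa)$ coordinatewise, with $\nu\to\infty$.

Once $J_+$ is known, Condition 1 is a linear program with integer data, and so is solvable in polynomial time. The basis in Condition 2 can be computed with entries of polynomial bit length, and the products are evaluated by repeated squaring.
\end{proof}

\begin{theorem}
Computing an exact sequential equilibrium, including its beliefs, is FIXP-complete for games with three or more players.
\end{theorem}

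\begin{proof}
For a profile $b$, let $b^\eps$ mix $b$ with the uniform profile, giving weight $\eps$ to the latter. We use a program with two stages. In the first, $\Phi_1(\eps,b)$ is the set of profiles that, at every information set, are supported on the maximizers of $U_a(b^\eps,\mu_{b^\eps})$. This correspondence has a closed graph and convex values, and choosing the first maximizer is a selection. The second stage computes $\mu_{b^\eps}$.

Every limit run $(b,\mu)$ is consistent by definition. An action with $b_a>0$ is a maximizer in all sufficiently late runs, and hence in the limit. So every limit run is a sequential equilibrium. Lemma~\ref{lem:cons} supplies a verifier, and Theorem~\ref{thm:main}(a) gives membership.

For hardness, write a three-player normal-form game as a tree in which no player observes the others' moves. Its sequential equilibrium strategies are Nash equilibria.
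\end{proof}

\section{Fair Division}\label{sec:fair}

\subsection{Warm-up: Envy-free cake cutting with closed preferences}

Represent a division into $n$ intervals by its vector of lengths $x$ in the simplex $\Delta$. Let $\mathcal C_{ij}\subseteq\Delta$ be the set of divisions at which agent $i$ is willing to choose piece $j$. As in Su \cite{Su}, we assume only that these sets are closed, that they cover $\Delta$ for each $i$, and that $x\in\mathcal C_{ij}$ implies $x_j>0$. A division is \emph{envy-free} if $x\in\mathcal C_{i\pi(i)}$ for all $i$, for some permutation $\pi$.

\begin{theorem}
If a real algorithm decides membership in the sets $\mathcal C_{ij}$, then computing an exact envy-free division is in FIXP.
\end{theorem}

\begin{proof}
We adapt the matching argument of \cite{F23,F24}, using one query on $(x,y_1,\dots,y_n)\in\Delta^{n+1}$. Map $y_i$ to the distributions supported on $\{j:x\in\mathcal C_{ij}\}$. Map $x$ to the distributions supported on the pieces of least demand $d_j=\sum_iy_{ij}$. This is a valid Kakutani query.

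Consider a fixed point. An empty piece would have demand zero, and then so would every nonempty piece, contradicting $\sum_jd_j=n$. Hence no piece is empty, and all demands equal $1$. The matrix $y$ is doubly stochastic, so its support contains a permutation. Apply Theorem~\ref{thm:machine}.
\end{proof}

\subsection{Consensus halving}

In \emph{consensus halving}, $n$ agents have nonnegative densities on an interval. We must place at most $n$ cuts and label the pieces $+1$ or $-1$ so that every agent's \emph{signed value}, the integral of her density times the label, is zero. A solution lists the cuts from left to right.

In the \emph{Borsuk--Ulam problem}, we are given a division-free arithmetic circuit $f:\R^{N+1}\to\R^N$, and must find $z$ with $\|z\|_1=1$ and $f(z)=f(-z)$. The class BU consists of the problems that reduce to it. Deligkas et al.\ \cite{DFMS} showed that consensus halving is in BU when the cumulative valuations are given by circuits. Their reduction recovers the cuts by a piecewise-linear map. Our converse reduction is an SL-reduction.

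\begin{theorem}\label{thm:ch}
Exact consensus halving is BU-complete, even for explicitly given piecewise-linear densities.
\end{theorem}

\paragraph{Features of our proof and the previous results.} We use the layout of Filos-Ratsikas, Hollender, Sotiraki and Zampetakis \cite{FHSZ}, with a coordinate region, several copies of a circuit, and feedback agents. Batziou, Hansen and H{\o}gh \cite{BHH} used it to prove BU$_a$-completeness. The obstacle to exactness is that stray cuts may corrupt some of the copies. We perturb $f$ so that stray cuts cannot occur at all, and then undo the perturbation with the rounding gate.

\subsubsection{Preprocessing}

Let $Q=[-1,1]^{N+1}$, and let $Q_2\subseteq\partial Q$ be the set of points with at least two coordinates in $\{-1,1\}$. Take parameters $r\gg E\gg\tau$, where $E$ is an $N\times(N+1)$ matrix of symbols. Define
\[\nu(x)=\frac{x}{\max\{1,\|x\|_1\}},\qquad h(x)=f(\nu(x))-f(-\nu(x))+Ex .\]
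The map $h$ is odd. Let $V$ be a verifier for the solutions of the Borsuk--Ulam instance.

\begin{lemma}\label{lem:bu}
The parameters can be given positive real values, computed by a circuit of polynomial size, such that:
\begin{enumerate}
\item $\|h(x)\|_\infty>\tau$ for all $x\in Q_2$;
\item if $x\in\partial Q$ and $h(x)=0$, and $u$ satisfies the equation of the rounding gate on input $c=\nu(x)$, then $V$ accepts $c+ru$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:inst}, it suffices to prove both statements over $\Omega$. Let $x\in\partial Q$ be a zero of $h$, with $x_l\in\{-1,1\}$. Let $L'$ be the field of series in the entries of $E$ outside column $l$. The equation $h(x)=0$ shows that the $N$ entries of column $l$ lie in $L'(x)$. So $L'(x)$ has transcendence degree exactly $N$ over $L'$.

This has two consequences. First, $x\notin Q_2$. The minimum of $\|h\|_\infty$ on $Q_2$ is therefore a positive element of $\Omega_E$, and it exceeds $\tau$. Second, $x$ is algebraic over $\Omega_E$, so it does not involve $r$. Since $\|c\|_1=1$ and $f(c)-f(-c)=-Ex$ is infinitesimal, $V$ accepts $\st(c)$. Proposition~\ref{prop:round} now applies.
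\end{proof}

Next, we put the computation into a form that agents can enforce. A \emph{system} has variables in $[-1,1]$, among them inputs $\xi_0,\dots,\xi_N$. Every other variable $z$ has one equation $z=\clip(T_z)$. Here $T_z$ is a rational linear combination of $1$ and of terms $\zeta$, $\zeta^2$ and $|\zeta|$, where $\zeta$ ranges over the variables other than $z$. Cyclic dependencies are allowed.

A system can compute $m=(a+b)/2$ and $e=(a-b)/2$. From these it obtains $ab=m^2-e^2$, $\max\{a,b\}=m+|e|$ and $\min\{a,b\}=m-|e|$. It can therefore simulate any arithmetic circuit with positive divisors, by storing each value as a fraction $p/q$ with $p\in[-1,1]$ and $q\in(0,1]$. For example, a sum has numerator $(pq'+p'q)/2$ and denominator $qq'/2$. Finally, the equation $z=\clip(p/q)$ is equivalent to $z=\clip(z+p-qz)$, which is expressible using a copy of $z$.

We thus obtain a system of polynomial size, every solution of which contains:
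\begin{itemize}
\item[-] the vector $o=\clip(h(\xi)/\tau)$;
\item[-] a vector $u$ satisfying the equation of the rounding gate on input $c=\nu(\xi)$;
\item[-] the vector $y=\clip(c+ru)$, and a copy $y'$ of it, with $T_{y'_i}=y_i$.
\end{itemize}

\subsubsection{The proof of Theorem~\ref{thm:ch}}

\paragraph{The interval.} The interval starts with unit intervals $C_0,\dots,C_N$. Given a labelling, let $x_l\in[-1,1]$ be the signed length of $C_l$. Then come $2N+1$ \emph{blocks}, each a copy of the system. Within a block, each variable $z$ has four consecutive intervals $R_z^+,I_z^+,R_z^-,I_z^-$. The $R$-intervals have unit length, and the $I$-intervals are copies of $[-2,2]$.

A block is \emph{clean} if the label changes exactly once inside each of its $I$-intervals, and nowhere else in its interior. Let $\sigma$ be the first label of a clean block. Then $R_z^+$ and the left part of $I_z^+$ have label $\sigma$, while $R^-_z$ and the left part of $I^-_z$ have label $-\sigma$. If the cut in $I_z^+$ is at position $\zeta_z$, we give $z$ the value $\clip(\zeta_z)$.

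\paragraph{The agents.} Let $\rho_z$ be the density on $[-2,2]$ that equals $1/2$ on $[-1,1]$ and a constant $K_z$ elsewhere. A single cut at $\zeta$, with label $+1$ on its left, gives $\rho_z$ the signed value $\psi_z(\zeta)=2\int_0^\zeta\rho_z$. This function is strictly increasing and is the identity on $[-1,1]$. There are three kinds of agents.

\begin{itemize}
\item[-] The \emph{twin agent} of $z$ has density $\rho_z$ on both $I_z^+$ and $I_z^-$. In a clean block, she forces the two cuts to have the same position.

This lets other agents read $z$. Given a continuous piecewise-quadratic function $\varphi$ on $[-1,1]$, write $\varphi'=f^+-f^-$ with $f^\pm\ge0$ piecewise linear. Placing the densities $f^\pm/2$ on the middle parts $[-1,1]$ of $I_z^\pm$ yields the signed value $\sigma\cdot(\varphi(z)+\text{const})$. The constant can be set arbitrarily by a uniform density on $R_z^+$ or $R_z^-$.

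\item[-] The \emph{main agent} of $z$ has density $\rho_z$ on $I_z^+$. If $z$ is not an input, she also has reading densities with signed value $-\sigma T_z$. If $z=\xi_l$, she instead has density $1$ on $C_l$. We choose $K_z$ larger than her total mass outside $I_z^+$.

In a clean block, she enforces $\psi_z(\zeta_z)=T_z$, and hence $z=\clip(T_z)$. For an input, she enforces $\xi_l=-\sigma x_l$.

\item[-] For $j=1,\dots,N$, the $j$th \emph{feedback agent} has density $1/2$ on the middle part of $I^+_{o_j}$ in every block. Any block contributes at most $1$ in absolute value to her signed value. Since $h$ is odd, a clean block contributes
\[\sigma\,\clip\big(h_j(-\sigma x)/\tau\big)=-\clip\big(h_j(x)/\tau\big).\]
\end{itemize}

\paragraph{Arguing exactness.} Consider any solution. By the choice of $K_z$, the main agent of $z$ forces a label change inside $I_z^+$. The twin agent then forces one inside $I_z^-$. The number of agents is the number of $I$-intervals plus $N$, so at most $N$ further label changes are available.

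It follows that some $C_l$ is uncut, so $x\in\partial Q$. It also follows that at least $N+1$ blocks are clean and at most $N$ are not. The feedback agents therefore enforce $|\clip(h_j(x)/\tau)|\le N/(N+1)$, which gives $\|h(x)\|_\infty<\tau$.

By the first part of Lemma~\ref{lem:bu}, $x\notin Q_2$. So $N$ of the intervals $C_l$ contain a label change, and these use up all the remaining cuts. Every block is then clean, and the feedback agents enforce $h(x)=0$ exactly.

In the first block, $\xi=-\sigma x$ is a zero of $h$ on $\partial Q$. By the second part of Lemma~\ref{lem:bu}, $c+ru$ solves the Borsuk--Ulam instance. It lies in $Q$, so it equals $y$. Since $T_{y'_i}=y_i\in[-1,1]$, the cut in $I^+_{y'_i}$ is at position exactly $y_i$. All cuts are accounted for, so the index of this cut is known in advance. This is an SL-reduction. \qed

\section{Conclusion and Future Work}\label{sec:end}

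We have shown that FIXP contains every efficiently verifiable problem whose solutions are limits of Kakutani fixed points with efficient selections, and that the class has a natural machine model. A membership proof can therefore follow an existence proof through its case distinctions and its passage to the limit.

The verifier is the real restriction. The rounding gate returns an accepted point close to the limit, which need not be the limit itself. Our results thus do not decide whether an exact trembling hand perfect equilibrium of a multi-player game can be found in FIXP, since we have no efficient test for perfection. A second question is whether the selection algorithms in a Kakutani program may themselves call the oracle. Finally, our circuits rely on doubly exponentially small constants, so they do not provide the general gate for approximate PPAD-membership asked for in \cite{F24}.

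\end{document}
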